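\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\title{Rigidity and modularity of anyons in two-dimensional spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
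Let $\omega$ be a pure state of a quantum spin system on $\bbZ^2$ whose mutual information decays summably with distance. We prove that $\omega$ has finitely many anyon types. If $\omega$ also satisfies Haag duality for cones, the usual hypothesis under which anyons can be fused, then every anyon has an antiparticle, and the anyons generate a unitary modular tensor category. The rank and the quantum dimensions are bounded explicitly. The decay hypothesis holds for every local commuting projector Hamiltonian with a unique frustration-free ground state. Rigidity is obtained from the growth argument of Etingof and Penneys: an anyon without a dual would produce $n!$ orthogonal fusion channels, while an entropy inequality allows only exponentially many.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our references for von Neumann algebras and for quantum entropy are \cite{Ta} and \cite{OP}. Fix $q\ge2$. For $X\subset\bbZ^2$ let $\cA(X)=\bigotimes_{x\in X}M_q(\bbC)$, and let $\omega$ be a pure state of $\cA=\cA(\bbZ^2)$. We let $\cA$ act on the GNS space $(\cH,\Omega)$ of $\omega$, call this representation $\iota$, and put $\cR(X)=\cA(X)''$.

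A \emph{cone} is a set $\{x\in\bbZ^2:\arg(x-p)\in[a,b)\}$ with apex $p\in\bbR^2\setminus\bbZ^2$ and $0<b-a<2\pi$. The complement of a cone is again a cone. A \emph{sector} is a representation of $\cA$ whose restriction to $\cA(\Lambda)$ is unitarily equivalent to that of $\iota$ for every cone $\Lambda$. An \emph{anyon} is an irreducible sector. We say that $\omega$ satisfies \emph{Haag duality} if $\cR(\Lambda^c)'=\cR(\Lambda)$ for all cones. In that case the sectors form a braided $C^*$-tensor category \cite{N1,Og}, by an adaptation of \cite{DHR}.

The anyons of a gapped spin system are expected to generate a unitary modular tensor category \cite[App.~E]{Kit}. The construction of the category does not show that duals exist, that there are finitely many anyons, or that the braiding is nondegenerate. We derive all three properties from decay of correlations.

Write $I(X:Y)$ for the mutual information. We say that $\omega$ has \emph{summable decay} if there is a non-increasing $f:[0,\infty)\to[0,\infty)$ with $\int_0^\infty tf(t)\,dt<\infty$ such that
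\begin{equation}\label{eq:D}
I(X:Y)_\omega\le\sum_{x\in X}f(\dist(x,Y))
\qquad\text{for all disjoint finite }X,Y\subset\bbZ^2.
\end{equation}
Thus any power law $f(t)=O(t^{-2-\eps})$ is allowed, and no translation invariance is required. Set
\[
\kappa:=12\sup_{p\in\bbR^2}\sum_{x\in\bbZ^2}f(|x-p|/3)<\infty .
\]

\begin{thm}\label{thm:main}
Suppose that $\omega$ has summable decay.
\begin{enumerate}[label=(\roman*)]
\item Up to equivalence there are at most $e^\kappa$ anyons.
\item Suppose also that $\omega$ satisfies Haag duality. Then every sector is a direct sum of anyons, every anyon $\rho$ is rigid with $d(\rho)^2\le e^\kappa$, and the finite direct sums of anyons form a unitary modular tensor category.
\end{enumerate}
\end{thm}

The two parts are proved in \S\ref{sec:finite} and \S\ref{sec:main}. In \S\ref{sec:comm} we check \eqref{eq:D} for commuting Hamiltonians, which gives:

\begin{cor}\label{cor:comm}
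Let $\Pi_x$, $x\in\bbZ^2$, be commuting projections, with $\Pi_x$ supported within distance $\ell$ of $x$. Suppose that exactly one state $\omega$ satisfies $\omega(\Pi_x)=1$ for all $x$. Then $\omega$ has at most $q^{24\pi(6\ell+1)^2}$ anyons. If $\omega$ satisfies Haag duality, they generate a unitary modular tensor category.
\end{cor}

We do not prove that every gapped ground state satisfies the two hypotheses of Theorem \ref{thm:main}; see \S\ref{sec:gapped}.

To our knowledge, even Corollary \ref{cor:comm} was open. The sectors have been determined for particular models, including the toric code \cite{N1,N2}, quantum doubles \cite{FN,BHNV} and Levin--Wen models \cite{BK}. The general results we know assume some finiteness or exact structure in advance. Naaijkens \cite{N2} bounds the number of anyons by the index of a two-cone inclusion, when that index is finite. Haah \cite{Ha} defines particle types and an $S$-matrix for commuting Hamiltonians whose logical algebras on annuli are assumed to be stable. Shi, Kato and Kim \cite{SKK} derive fusion rules and antiparticles from two exact entropy identities, one of which can fail for commuting Hamiltonians because of spurious contributions to the entropy, cf.~\cite{ZH}. In relativistic field theory, antiparticles were constructed for massive particles by Fredenhagen \cite{Fr}, and modularity was proved for conformal nets of finite two-interval index by Kawahigashi, Longo and M\"uger \cite{KLM}.

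Our approach to rigidity is that of Etingof and Penneys \cite{EP}. They show that if the unit is a summand of $Y\otimes X$ in a braided category and the indecomposable object $X$ is not rigid, then the $n!$ permutation braids on $X^{\otimes n}$ are linearly independent.\footnote{Other recent uses of growth arguments of this kind concern vertex operator algebras \cite{Mc} and graph parameters \cite{Wh}. In the operator-algebraic setting, the functional used to close up the braids is the Markov trace of \cite{DHR,FRS}.} To use this we must supply a growth bound and an object $Y$.

\begin{prop}\label{prop:growth}
Under the hypotheses of Theorem \ref{thm:main}(ii), any anyons $\sigma_1,\dots,\sigma_m$ satisfy
\[
\dim\Hom(\iota,\sigma_1\otimes\cdots\otimes\sigma_m)\le e^{m\kappa/2}.
\]
\end{prop}

\begin{prop}\label{prop:nonneg}
Under the same hypotheses, for every anyon $\rho$ there is an anyon $\bar\rho$ such that $\iota$ is a direct summand of $\bar\rho\otimes\rho$.
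\end{prop}

Both rest on Lemma \ref{lem:cut}, which says that access to the tail of a cone, where a state looks like $\omega$, reveals at most $\kappa$ additional units of information. Its proof adapts the checkerboard argument of Bravyi, Poulin and Terhal \cite{BPT} in the entropic form due to Kim \cite{Kim}. Counting anyons by the information stored around an annulus also appears in \cite{SKK,Le}. The object $Y$, and the proof of nondegeneracy, follow the strategy of \cite{KLM}, with Lemma \ref{lem:cut} replacing their finite index assumption.

\section{Proofs}

Until \S\ref{sec:comm}, the state $\omega$ has summable decay. When an apex has been fixed, $B_r$ is the set of lattice points within distance $r$ of it. Two cones are \emph{separated} if they have the same apex and the closures of their arcs of directions are disjoint. A representation of $\cA$ is \emph{normal on} $X$ if its restriction to $\cA(X)$ extends normally to $\cR(X)$.

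\subsection{Auxiliary lemmas}

We consider states $\theta$ on $M_D(\bbC)\otimes\cA$ and call the first factor the \emph{reference system} $P$. For infinite $W\subset\bbZ^2$, the quantity $I(P:W)_\theta$ is the supremum over finite subsets of $W$. We use four standard facts.

\begin{enumerate}[label=(E\arabic*)]
\item (Strong subadditivity.) For disjoint finite systems, $S(X|YZ)\le S(X|Y)$ and $S(X|Y)+S(X|Z)\ge0$. In particular $|S(X|Y)|\le S(X)$, so $I(Z:XY)\le I(Z:Y)+2S(X)$.
\item (Continuity, \cite{Wi}.) There is a universal function $\eta$, with $\eta(t)\to0$ as $t\to0$, such that two states within norm distance $t$ on $M_D(\bbC)\otimes\cA(W)$ have values of $I(P:W)$ differing by at most $\eta(t)(1+\log D)$.
\item (Martingale convergence and monotonicity, \cite[Ch.~5]{OP}.) If $\theta$ is normal in a representation $\pi$ of $\cA$, then $I(P:W)$ equals the mutual information between $P$ and $\pi(\cA(W))''$. It dominates the mutual information between $P$ and any von Neumann subalgebra.
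\item (Uhlmann's theorem.) Let $\cN\subset\cM$ be von Neumann algebras with normal states $\chi$ on $\cN$ and $\psi$ on $\cM$. Then $\chi$ has a normal extension $\psi'$ to $\cM$ with $\|\psi'-\psi\|\le2\|\psi|_{\cN}-\chi\|^{1/2}$.\footnote{Represent $\psi$ by a vector $\xi$. After amplifying, there is an $\cN$-linear isometry from $L^2(\cN)$ that sends the positive vector of $\psi|_\cN$ to $\xi$. The image of the positive vector of $\chi$ defines $\psi'$, and the estimate is the Powers--St\o rmer inequality.}
\end{enumerate}

Every $\cR(X)$ is a factor, since its center commutes with $\cA$.

\begin{lem}\label{lem:basic}
\mbox{}
\begin{enumerate}[label=(\roman*)]
\item If $\psi$ is a normal functional on $\cR(X)$, then the norm of $\psi-\psi(1)\omega$ on $\cA(X\setminus B_r)$ tends to $0$ as $r\to\infty$.
\item If $U,V$ are separated cones, then multiplication gives an isomorphism $\cR(U)\bar\otimes\cR(V)\cong\cR(U\cup V)$.
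\item For every cone $\Lambda$, the factor $\cR(\Lambda)$ is infinite. A nonzero representation of $\cA$ on a separable Hilbert space is a sector if and only if it is normal on every cone.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Kadison transitivity, the vectors $u\Omega$, with $u$ a unitary of finite support, are dense in the unit sphere. Their states agree with $\omega$ outside a ball, and they span a dense subspace of the predual.

(ii) For $x\in U$, the distance $\dist(x,V)$ is at least a fixed multiple of the distance from $x$ to the apex. Hence $I(U:V)_\omega<\infty$ by \eqref{eq:D}. This is the relative entropy of $\omega|_{\cA(U\cup V)}$ with respect to the product of its marginals, so that state is normal in the product representation. Both GNS representations are factorial, so they are quasi-equivalent.

(iii) For a square $X$, purity and \eqref{eq:D} give $2S(X)=I(X:X^c)=o(|X|)$, uniformly in the position of $X$. If $\cR(\Lambda)$ were finite, we could apply (i) to its trace. By continuity of entropy, large distant squares in $\Lambda$ would then have $S(X)\ge\frac12|X|\log q$, a contradiction.

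Now let $\pi$ be normal on every cone. Then $\pi(\cA(\Lambda))'$ contains a unital copy of $\cR(\Lambda^c)$, so it is properly infinite, and the same holds for $\iota$. Two normal representations of a factor on separable Hilbert spaces with properly infinite commutants are unitarily equivalent. The converse is clear.
\end{proof}

In particular, nonzero subrepresentations of sectors are sectors.

Let $\Lambda$ be a cone. Choose $0<\alpha\le1$, at most the opening angle of $\Lambda$, such that widening $\Lambda$ by the angle $2\alpha$ on each side gives a cone $\Lambda^+$. Write $|x|$ for the distance to the apex, and put
\[
\delta(r):=3\sum_{|x|>r}f(\alpha|x|/2),\qquad \eta_1(\eps):=2\eta(2\sqrt\eps).
\]
Then $\delta(r)\to0$ as $r\to\infty$, and $\eta_1(\eps)\to0$ as $\eps\to0$.

\begin{lem}\label{lem:cut}
Let $\theta$ be a state on $M_D(\bbC)\otimes\cA$ whose restriction to $\cA(\Lambda^+\setminus B_{r/2})$ is within $\eps$ of $\omega$. Let $W\subset\bbZ^2$ contain $(\Lambda^+\setminus\Lambda)\setminus B_{r/2}$ and be disjoint from $\Lambda\setminus B_{r/2}$. Then
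\[
I\bigl(P:W\cup(\Lambda\setminus B_r)\bigr)_\theta\le I(P:W)_\theta+\kappa+\delta(r)+\eta_1(\eps)(1+\log D).
\]
\end{lem}

\begin{proof}
Fix $s>r$. For an arc $J$, let $J^{\alpha}$ be $J$ widened by $\alpha$ on each side. Define a cell and the cross around it by
\begin{align*}
Q&=\{\arg x\in J,\ r<|x|\le s\},\\
Q^\times&=\{\arg x\in J^{\alpha},\ r<|x|\le s\}\cup\{\arg x\in J,\ r/2<|x|\le2s\}.
\end{align*}
Let $Q_0$ be the cell of the arc of $\Lambda$, and let $Q_+,Q_-$ be the cells of the two adjacent arcs of length $\alpha$. Their crosses lie in the box $Y=\Lambda^+\cap(B_{2s}\setminus B_{r/2})$. For each of these cells put
\[
\Delta(Q):=S(Q)_\omega+S(Q\,|\,Q^\times\setminus Q)_\omega=I(Q:(Q^\times)^c)_\omega,
\]
where the equality follows from purity and (E3).

We first bound $\Delta(Q)$. Let $x\in Q$ and $y\notin Q^\times$ satisfy $|x-y|<\alpha|x|/2$. The angle between $x$ and $y$ is at most $\frac\pi2|x-y|/|x|<\alpha$, and $r/2<|y|\le 2s$. Since $y\notin Q^\times$, it follows that $\arg y\notin J$ and $|y|\notin(r,s]$. So one of the four corners $p_i$ of $Q$ has both polar coordinates between those of $x$ and $y$, and then $|x-p_i|\le(1+\frac\pi2)|x-y|\le3|x-y|$. Thus for all $x\in Q$,
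\[
\dist(x,(Q^\times)^c)\ge\min\bigl(\alpha|x|/2,\ \min_i|x-p_i|/3\bigr).
\]
By \eqref{eq:D}, $\Delta(Q)\le(\kappa+\delta(r))/3$.

Let $W'$ be a finite subset of $W$ containing $W\cap Y$, and let $G=W'\setminus(Q_+\cup Q_-)$. Suppose first that $\theta=\omega$ on $\cA(Y)$. The chain rule gives
\[
I(P:W'Q_0)=I(P:G)+I(P:Q_0|G)+I(P:Q_+|GQ_0)+I(P:Q_-|GQ_0Q_+).
\]
The first term is at most $I(P:W')$. Since $G$ is disjoint from $Q_0^\times$, (E1) gives
\[
I(P:Q_0|G)\le S(Q_0)-S(Q_0|PG)\le\Delta(Q_0).
\]
In each of the last two terms, the conditioning set $Z$ contains $Q_\pm^\times\setminus Q_\pm$. So (E1) gives
\[
I(P:Q_\pm|Z)=S(Q_\pm|Z)-S(Q_\pm|PZ)\le\Delta(Q_\pm).
\]
Therefore $I(P:W'Q_0)\le I(P:W')+\kappa+\delta(r)$.

In general, (E4) provides a state on $M_D(\bbC)\otimes\cA(W'\cup Y)$ that equals $\omega$ on $\cA(Y)$ and is within $2\sqrt\eps$ of $\theta$. Apply the last inequality to it, and use (E2) on both sides. Finally take the supremum over $W'$ and $s$.
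\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}\label{sec:finite}

A sector $\rho$ acting on $\cH$ is \emph{localized} in a set $X$ if it is the identity on $\cA(X^c)$. By definition, every sector is equivalent to one localized in any prescribed cone.

Let $\rho_1,\dots,\rho_D$ be inequivalent anyons localized in $\Lambda$. Let $\theta$ be the state in which $P$ holds a uniformly random classical label $j$ and $\cA$ is in the state $\langle\Omega,\rho_j(\cdot)\Omega\rangle$. These states agree on $\cA(\Lambda^c)$, so $I(P:\Lambda^c)=0$. They are normal on $\Lambda^+$, so Lemmas \ref{lem:basic}(i) and \ref{lem:cut} give
\[
I(P:(\Lambda\cap B_r)^c)\le\kappa+o(1)\qquad(r\to\infty).
\]
The set $\Lambda\cap B_r$ is finite, so the $\rho_j$ remain mutually disjoint on the algebra of its complement. By (E3) the left side equals $\log D$. Hence $D\le e^\kappa$. \qed

\subsection{Complete reducibility}

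From here through \S\ref{sec:main} we assume Haag duality. We recall the tensor structure from \cite{N1,Og}.

If $\rho,\sigma$ are localized in a cone $\Lambda$, then $\rho(\cA(\Lambda))$ and $\Hom(\rho,\sigma)$ lie in $\cR(\Lambda)$. Fix a \emph{forbidden direction}, call a cone \emph{allowed} if the closure of its arc omits that direction, and let $\cB$ be the norm closure of the union of the $\cR(\Lambda)$ over allowed cones. A sector localized in an allowed cone extends uniquely to an endomorphism of $\cB$ that is normal on each of these algebras. The tensor product is composition, written $\rho\sigma$, and $S\otimes T=S\rho(T)$ when $S$ has source $\rho$. There is a unitary braiding $c$, with $c_{\rho,\sigma}=1$ whenever $\rho$ and $\sigma$ are localized in disjoint allowed cones with that of $\rho$ on the left.

\begin{lem}\label{lem:ss}
Every sector is a direct sum of anyons.
\end{lem}

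\begin{proof}
Otherwise, passing to a subrepresentation, we find a sector $\rho$ such that $\End(\rho)=\rho(\cA)'$ has no minimal projections. Such an algebra has a normal state $\chi$ whose centralizer has no minimal projections \cite[Lem.~2.1]{HU}. Since $\rho(\cA)''$ is properly infinite, $\chi$ is the state of a unit vector $\xi$.

Given $D$, choose projections $e_1,\dots,e_D$ in the centralizer with sum $1$ and $\chi(e_j)=1/D$. Let $\theta$ be the state in which $P$ holds a uniformly random label $j$ and $\cA$ is in the state $D\langle e_j\xi,\rho(\cdot)e_j\xi\rangle$. The marginal of $\theta$ on $\cA$ does not depend on $D$. For $i\ne j$ and $T\in\End(\rho)$ we have $\chi(e_iTe_j)=0$. So the subspaces $\overline{\End(\rho)e_j\xi}$ are orthogonal, and their projections lie in $\rho(\cA)''$. Thus $I(P:\bbZ^2)=\log D$, and (E1) gives
\begin{equation}\label{eq:lower}
I(P:B_r^c)\ge\log D-2|B_r|\log q .
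\end{equation}

Localize $\rho$ in a cone $U$, and choose a cone $\Lambda$ with $U$ and $\Lambda^c$ separated. Then $\End(\rho)\subset\cR(U)$, and $\xi$ defines a normal state on $\cR(U)\bar\otimes\cR(\Lambda^c)$. This state is a norm limit of finite sums of product functionals. Fix $\eps>0$ and put $W=\Lambda^c\setminus B_{r/2}$. By Lemma \ref{lem:basic}(i), for large $r$ the state is within $\eps$ of a product state on $\cR(U)\otimes\cA(W)$. Hence $I(P:W)\le\eta(\eps)(1+\log D)$ for every $D$. For large $r$, the hypothesis of Lemma \ref{lem:cut} also holds for every $D$.

Choose $\eps$ with $\eta(\eps)+\eta_1(\eps)\le\frac12$, and fix such an $r$. Lemma \ref{lem:cut} gives
\[
I(P:B_r^c)\le\kappa+\delta(r)+\tfrac12(1+\log D).
\]
This contradicts \eqref{eq:lower} as $D\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:growth}}

Choose allowed cones $\Lambda_1,\dots,\Lambda_m$ with a common apex and disjoint widenings $\Lambda_i^+$. We may assume that $\sigma_i$ is localized in $\Lambda_i$. Let $T_1,\dots,T_D\in\Hom(\iota,\sigma_1\cdots\sigma_m)$ satisfy $T_j^*T_k=\delta_{jk}$, and put
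\[
\Phi_0=D^{-1/2}\sum_j|j\rangle\otimes T_j\Omega\in\bbC^D\otimes\cH .
\]
We move the anyons outward one at a time, until the regions containing them know almost nothing about $P$.

Fix $\eps>0$. We shall choose radii $0<2t_i<r_i$ and unitaries $u_i\in\cR(\Lambda_i)$. Writing $\Phi_i=u_i\Phi_{i-1}$ and $X_i=\Lambda_i\cap(B_{r_i}\setminus B_{t_i})$, we require:
\begin{enumerate}[label=(\alph*)]
\item $\Ad u_i\circ\sigma_i$ is localized in $\Lambda_i\setminus B_{t_i}$;
\item the state of $\Phi_i$ on $PX_1\cdots X_i$ is within $\eps$ of the product of the state of $\Phi_{i-1}$ on $PX_1\cdots X_{i-1}$ with some state on $X_i$;
\item the state of $\Phi_i$ is within $\eps$ of $\omega$ on $\Lambda_i^+\setminus B_{r_i/2}$, and $\delta(r_i)\le\eps$.
\end{enumerate}

Suppose the first $i-1$ choices have been made. For every $t$, the set $\Lambda_i\setminus B_t$ contains a cone, so there is a unitary $u(t)$ with $\Ad u(t)\circ\sigma_i$ localized in it. By Haag duality $u(t)\in\cR(\Lambda_i)$. Let $a_t$ be any contraction in $\cA(\Lambda_i\setminus B_t)$, and put $y_t=u(t)^*a_tu(t)$. Then $y_t$ commutes with $\sigma_i(\cA(B_t))$. Since $\sigma_i$ is irreducible, every weak limit point of $y_t$ as $t\to\infty$ is a scalar. So $y_t-\langle\Omega,y_t\Omega\rangle\to0$ weakly, for every choice of the $a_t$.

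For $b\in M_D(\bbC)\otimes\cA(X_1\cup\dots\cup X_{i-1})$, which commutes with $u(t)$, it follows that
\[
\langle u(t)\Phi_{i-1},\,ba\,u(t)\Phi_{i-1}\rangle-\langle\Phi_{i-1},b\Phi_{i-1}\rangle\,\langle u(t)\Omega,a\,u(t)\Omega\rangle\longrightarrow0
\]
uniformly in the contractions $a\in\cA(\Lambda_i\setminus B_t)$. As $b$ ranges over a fixed finite dimensional algebra, for large $t_i$ the unitary $u_i=u(t_i)$ satisfies (a) and (b), whatever $r_i$ is. Now choose $r_i$ to satisfy (c), using Lemma \ref{lem:basic}(i). The later unitaries commute with $\cA(\Lambda_1^+\cup\dots\cup\Lambda_i^+)$, so they do not disturb (b) or (c).

Consider the state of $\Phi_m$. Put $X=\bigcup_iX_i$, and let $W$ be the complement of $\bigcup_i(\Lambda_i\setminus B_{t_i})$. Since $\sigma_k(u_i)=u_i$ for $k\ne i$, the isometries $u_1\cdots u_mT_j$ intertwine $\iota$ with the product of the sectors $\Ad u_i\circ\sigma_i$. By (a) they commute with $\cA(W)$, so $I(P:W)=0$. By (c), we may apply Lemma \ref{lem:cut} to the $m$ cones in turn, and we get
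\[
I(P:X^c)\le m\bigl(\kappa+\eps+\eta_1(\eps)(1+\log D)\bigr).
\]
By (b) and (E2), $I(P:X)\le\eta(m\eps)(1+\log D)$. The state is pure and its marginal on $P$ is maximally mixed, so $I(P:X)+I(P:X^c)=2\log D$. Letting $\eps\to0$ gives $2\log D\le m\kappa$. \qed

\subsection{A sector attached to two cones}\label{sec:two}

Fix an apex $o$. A \emph{pair} is an ordered pair $(U,V)$ of separated cones with apex $o$. The complement of $U\cup V$ is the union of two separated cones $G_1,G_2$. Put
\[
\cN=\cR(U\cup V)\ \subset\ \cM=\cR(G_1\cup G_2)'.
\]
Then $\cN'\cap\cM=\cA'=\bbC$.

\begin{lem}\label{lem:E}
There is a unique normal conditional expectation $E:\cM\to\cN$, and it is faithful.
\end{lem}

\begin{proof}
Uniqueness and faithfulness hold for any inclusion with trivial relative commutant \cite[Ch.~IX, \S4]{Ta}. For existence, let $K$ be the set of normal states of $\cM$ that restrict to $\omega$ on $\cN$. We claim that $K$ is relatively weakly compact in $\cM_*$.

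If it is not, then by Akemann's criterion \cite{Ak}, \cite[Thm.~III.5.4]{Ta} there are $\gamma>0$, an infinite sequence of orthogonal projections $e_j\in\cM$, and states $\psi_j\in K$ with $\psi_j(e_j)\ge\gamma$. Extend each $\psi_j$ to a normal state on $B(\cH)$. Let $P$ hold a uniformly random label $j\le D$, with $\cA$ in the state $\psi_j$. Then $I(P:U\cup V)=0$. Using Lemma \ref{lem:basic}(i), apply Lemma \ref{lem:cut} to $G_1$ and then to $G_2$. This gives a finite set $X\subset G_1\cup G_2$ with $I(P:X^c)\le2\kappa+1$. But $\cR(X^c)=\cA(X)'$ contains the $e_j$, and measuring them identifies $j$ with probability at least $\gamma$. By (E3) and Fano's inequality, $I(P:X^c)\ge\gamma\log D-\log2$. This is impossible for large $D$, which proves the claim.

The algebra $\cN$ is hyperfinite, hence injective, so there is a conditional expectation $E:\cM\to\cN$, not yet known to be normal. Choose a net of normal states $\psi_i$ converging weak$^*$ to $\omega\circ E$. Their restrictions to $\cN$ converge weakly to $\omega$ in $\cN_*$. Passing to convex combinations, we may assume that these restrictions converge in norm. By (E4), we may then assume that $\psi_i\in K$. The claim now shows that $\omega\circ E$ is normal.

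Hence $x\mapsto\omega(b^*E(x)b)=\omega(E(b^*xb))$ is normal for every $b\in\cN$. The factor $\cN$ acts faithfully on $\overline{\cN\Omega}$, so $E$ is normal.
\end{proof}

Using Lemma \ref{lem:basic}(ii), define the normal conditional expectation $F=(\id\otimes\omega)\circ E:\cM\to\cR(U)$. Let $\cK$ be the separable Hilbert space obtained from $\cM\otimes\cH$ with the inner product
\[
\langle x\otimes\xi,y\otimes\zeta\rangle=\langle\xi,F(x^*y)\zeta\rangle .
\]
In $\cK$ we have $xa\otimes\xi=x\otimes a\xi$ for $a\in\cR(U)$. There are commuting normal actions on $\cK$ of $\cM$, by left multiplication, and of $\cR(U^c)$, on the second factor. So
\[
\tau(ab)(x\otimes\xi)=ax\otimes b\xi,\qquad a\in\cA(U),\ b\in\cA(U^c),
\]
defines a representation $\tau$ of $\cA$, which is normal on $U$ and on $U^c$.

\begin{lem}\label{lem:tau}
Let $(\tilde U,\tilde V)$ be a pair with $U\subset\tilde U$ and $V\subset\tilde V$, and mark its data with tildes. The inclusion $\cM\subset\tilde\cM$ induces an isometry $\cK\to\tilde\cK$ intertwining $\tau$ and $\tilde\tau$, and these representations are quasi-equivalent. Moreover, $\tau$ is a sector.
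\end{lem}

\begin{proof}
For cones $\Lambda\subset\tilde\Lambda$, Haag duality gives
\begin{equation}\label{eq:rel}
\cR(\tilde\Lambda)\cap\cR(\tilde\Lambda\setminus\Lambda)'=\cR(\Lambda).
\end{equation}
An element $x\in\cM$ commutes with $\cR(\tilde U\setminus U)$ and $\cR(\tilde V\setminus V)$, hence so does $\tilde E(x)\in\cR(\tilde U)\bar\otimes\cR(\tilde V)$. By \eqref{eq:rel} and the commutation theorem for tensor products, $\tilde E(x)\in\cN$. By uniqueness $\tilde E|_\cM=E$, so $\tilde F|_\cM=F$. This gives the isometry.

It clearly intertwines the actions of $\cA(U)$ and $\cA(\tilde U^c)$. For $b\in\cA(\tilde U\setminus U)$ and $x\in\cM$, we have $bx\otimes\xi=xb\otimes\xi=x\otimes b\xi$ in $\tilde\cK$. So it intertwines $\tau$ and $\tilde\tau$.

The three commuting algebras $\cR(\tilde V\setminus V)$, $\cM$ and $\cR(\tilde U\setminus U)$ generate $\tilde\cM$. Indeed, their joint commutant consists of the elements of $\cR(G_1)\bar\otimes\cR(G_2)$ that commute with both algebras $\cR(G_i\setminus\tilde G_i)$, and by \eqref{eq:rel} this is $\cR(\tilde G_1\cup\tilde G_2)$. It follows that the translates of $\cK$ under left multiplication by $\cR(\tilde V\setminus V)$ span a dense subspace of $\tilde\cK$. These multiplications commute with $\tilde\tau(\cA)$, so $\tau$ and $\tilde\tau$ are quasi-equivalent.

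Any two pairs are joined by a finite chain of inclusions: shrink both cones, then rotate them in small steps. So the quasi-equivalence class of $\tau$ is independent of the pair, and $\tau$ is normal on every cone with apex $o$. Every cone lies in the union of such a cone and a finite set. By Lemma \ref{lem:basic}(iii), $\tau$ is a sector.
\end{proof}

From now on, fix a pair $(U,V)$ such that the arc of $V$ contains the forbidden direction.

\subsection{Proof of Proposition \ref{prop:nonneg}}

Localize $\rho$ in $U$, and choose a unitary $v$ such that $\Ad v\circ\rho$ is localized in $V$. Then $v$ commutes with $\cA(G_1\cup G_2)$, so $v\in\cM$. For $a\in\cA(U)$ we have $\rho(a)v^*=v^*a$.

Consider the isometry $w:\cH\to\cK$ given by $w\xi=v^*\otimes\xi$. For $a\in\cA(U)$ and $b\in\cA(U^c)$,
\[
\tau(\rho(ab))\,w\xi=\rho(a)v^*\otimes b\xi=v^*a\otimes b\xi=w\,ab\,\xi .
\]
Thus $w\in\Hom(\iota,\tau\rho)$. By Lemmas \ref{lem:tau} and \ref{lem:ss}, $\tau$ is a direct sum of anyons. The component of $w$ in $\Hom(\iota,\bar\rho\rho)$ is nonzero for some summand $\bar\rho$. As $\iota$ is irreducible, this component is a multiple of an isometry. \qed

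\subsection{Proof of Theorem \ref{thm:main}(ii)}\label{sec:main}

The first assertion is Lemma \ref{lem:ss}.

\emph{Rigidity.} This step is the argument of \cite[\S2.2]{EP}. We give it in full, since we do not yet know that all morphism spaces are finite dimensional.

Let $\rho$ be an anyon, and let $R\in\Hom(\iota,\bar\rho\rho)$ be an isometry given by Proposition \ref{prop:nonneg}. Put $\phi(x)=R^*\bar\rho(x)R$ for $x\in\cB$. Then $\phi(\rho(x)y\rho(z))=x\phi(y)z$. Write $c_i=\rho^{i-1}(c_{\rho,\rho})$. These unitaries satisfy the braid relations, and $\lambda:=\phi(c_1)$ lies in $\End(\rho)=\bbC$. We claim that $\lambda\neq0$.

Suppose that $\lambda=0$. Let $b_0=1$ and $b_k=c_k\cdots c_1$. The braid relations give $c_i^{-1}b_k=b_kc_{i+1}^{-1}$ for $i<k$. So for $j<k$,
\[
b_j^*b_k=(c_k\cdots c_2)\,c_1\,(c_2^{-1}\cdots c_{j+1}^{-1}).
\]
Both bracketed factors lie in $\rho(\cB)$, so $\phi(b_j^*b_k)=0$. Taking adjoints, we get $\phi(b_j^*b_k)=\delta_{jk}$ for all $j,k$.

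Define families of $n!$ unitaries in $\End(\rho^n)$ by
\[
\mathcal T_1=\{1\},\qquad\mathcal T_n=\{b_j\rho(T):0\le j<n,\ T\in\mathcal T_{n-1}\}.
\]
Since $\phi(\rho(T)^*b_j^*b_k\rho(T'))=\delta_{jk}T^*T'$, induction gives $\phi^n(T^*T')=\delta_{T,T'}$ on $\mathcal T_n$. The isometry $R_n=\bar\rho^{\,n-1}(R)\cdots\bar\rho(R)R$ satisfies $R_n^*\bar\rho^{\,n}(x)R_n=\phi^n(x)$. Hence the morphisms $\bar\rho^{\,n}(T)R_n$, $T\in\mathcal T_n$, are orthonormal in $\Hom(\iota,\bar\rho^{\,n}\rho^n)$. Proposition \ref{prop:growth} gives $n!\le e^{n\kappa}$ for all $n$, which is absurd. This proves the claim.

Put $\bar R=c_{\bar\rho,\rho}R\in\Hom(\iota,\rho\bar\rho)$. Naturality of the braiding and the hexagon identity give $\rho(R)=c_{\bar\rho,\rho}\,\bar\rho(c_1)R$, so $\bar R^*\rho(R)=\lambda$. The other zig-zag $\mu=R^*\bar\rho(\bar R)$ lies in $\End(\bar\rho)=\bbC$, and
\[
\lambda=\phi(\bar R^*\rho(R))=R^*\bar\rho(\bar R^*)\,\bar\rho\rho(R)R=R^*\bar\rho(\bar R^*)RR=\bar\mu .
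\]
So $R$ and $\bar R/\bar\lambda$ solve the conjugate equations, and $\rho$ is rigid.

\emph{Dimensions.} In a $C^*$-tensor category with simple unit, rigid objects have finite dimensional endomorphism algebras. So a product of anyons is a finite direct sum of anyons. By part (i), these finite sums form a unitary braided fusion category. Write $\rho^n=\bigoplus_\sigma m_\sigma\sigma$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:growth},
\[
d(\rho)^{2n}\le\sum_\sigma m_\sigma^2\sum_\sigma d(\sigma)^2=\dim\Hom(\iota,\bar\rho^{\,n}\rho^n)\sum_\sigma d(\sigma)^2\le e^{n\kappa}\sum_\sigma d(\sigma)^2 .
\]
Letting $n\to\infty$ gives $d(\rho)^2\le e^\kappa$.

\emph{Nondegeneracy.} Let $\rho$ be an anyon whose double braiding with every anyon is trivial. We must show that $\rho\cong\iota$.

Choose a pair $(\tilde U,V)$ with $\tilde U$ wider than $U$ on both sides. Let $\rho_i\cong\rho$ be localized in the cone $\tilde U\cap G_i$, where $G_1$ is on the left of $U$, and let $v\in\Hom(\rho_1,\rho_2)$ be unitary. By Haag duality, $v\in\cR(\tilde U)\cap\cR(U^c)$.

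If $\sigma$ is an anyon localized in $U$, then $c_{\rho_1,\sigma}=c_{\sigma,\rho_2}=1$. By naturality, the double braiding of $\rho_1$ and $\sigma$ is $v^*\sigma(v)$, so $\sigma(v)=v$. In other words, the normal extensions of $\sigma$ to $\cR(\tilde U)$ and to $\cR(U^c)$ take the same value on $v$. This property is preserved by unitary equivalence and direct sums. By Lemma \ref{lem:ss}, it holds for $\tau$.

View $\cK$ inside $\tilde\cK$ as in Lemma \ref{lem:tau}, and let $x\in\cM$. The first extension of $\tau$, evaluated at $v$, sends $x\otimes\xi$ to $vx\otimes\xi$. The second sends it to $x\otimes v\xi=xv\otimes\xi$. Thus $y=vx-xv$ satisfies $\tilde F(y^*y)=0$. For $b\in\cR(V)$, replacing $x$ by $xb$ replaces $y$ by $yb$. So
\[
(\id\otimes\omega)\bigl(b^*\tilde E(y^*y)b\bigr)=0\qquad\text{for all }b\in\cR(V).
\]
Since $\cR(V)$ acts faithfully on $\overline{\cR(V)\Omega}$, we get $\tilde E(y^*y)=0$. By Lemma \ref{lem:E}, $y=0$. Therefore $v\in\cM'=\cR(G_1)\bar\otimes\cR(G_2)$.

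Choose a normal functional $\chi$ on $\cR(G_2)$ such that $v_1=(\id\otimes\chi)(v)\in\cR(G_1)$ is nonzero. For $a\in\cA(G_1)$ we have $v\rho_1(a)=av$ and $\rho_1(a)\in\cR(G_1)$, so $v_1\rho_1(a)=av_1$. The same identity holds for $a\in\cA(G_1^c)$, where $\rho_1(a)=a$. Thus $v_1$ is a nonzero element of $\Hom(\rho_1,\iota)$, and $\rho\cong\iota$. \qed

\subsection{Proof of Corollary \ref{cor:comm}}\label{sec:comm}

The states taking the value $1$ on every $\Pi_x$ form a face of the state space, so $\omega$ is pure. A unit vector of $\cH$ fixed by all the $\Pi_x$ defines the state $\omega$, so it is a multiple of $\Omega$.

Let $a$ have finite support, and let $\Pi$ be the product of those $\Pi_x$ whose supports meet it. The vector $\Pi a\Omega$ is fixed by every $\Pi_x$, so $\Pi a\Omega=\omega(a)\Omega$. If $b$ is supported at distance more than $2\ell$ from $a$, then $b$ commutes with $\Pi$, and
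\[
\omega(ba)=\langle\Omega,b\,\Pi a\Omega\rangle=\omega(a)\omega(b).
\]
Given disjoint finite $X,Y$, let $X_0=\{x\in X:\dist(x,Y)\le2\ell\}$. Then $I(X\setminus X_0:Y)=0$, so $I(X:Y)\le2|X_0|\log q$ by (E1). Thus \eqref{eq:D} holds with $f=2\log q$ on $[0,2\ell]$ and $f=0$ elsewhere. A disc of radius $6\ell$ contains at most $\pi(6\ell+1)^2$ lattice points, so $\kappa\le24\pi(6\ell+1)^2\log q$. Now apply Theorem \ref{thm:main}. \qed

\section{Remarks}

\subsection{States without summable decay}

Finite dimensional spins alone do not imply Theorem \ref{thm:main}(i). Take $q=4$. The sets $2^k\bbZ^2+(2^{k-1},0)$, $k\ge1$, are disjoint. Put a rescaled toric code ground state on each of them, with two qubits per site, and a pure product state on the remaining sites. An anyon of one copy \cite{N1}, tensored with the vacuum of the rest, is an anyon of the resulting pure state. So this state has infinitely many anyons.

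At the other extreme, a pure product state has $\kappa=0$. Theorem \ref{thm:main}(i) then says that its only anyon is $\iota$, as was shown in \cite{NO}.

\subsection{The role of growth}

For irreducible endomorphisms of an infinite factor, Longo's theorem \cite[Thm.~4.1]{Lo} offers another way to pass from the existence of cups and caps to duality, as Etingof and Penneys point out in \cite[\S3.1]{EP}. It does not bound the dimension. Proposition \ref{prop:growth} gives the dual and the bound together. Its proof uses neither duals nor semisimplicity, and its constant does not depend on the anyons involved.

\subsection{Gapped ground states}\label{sec:gapped}

Ogata \cite{Og} defines the category of sectors under an approximate form of Haag duality, and proves that it is unchanged by the quasi-local automorphisms that connect ground states in one gapped phase. So if one gapped ground state in a phase satisfies the hypotheses of Theorem \ref{thm:main}(ii), then the anyons generate a unitary modular tensor category throughout that phase.

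A spectral gap gives exponential decay of correlation functions. We do not know whether it gives \eqref{eq:D}, and Haag duality is a separate assumption in our argument. By Theorem \ref{thm:main}, a positive answer to the following question would establish modularity for all translation invariant systems with a unique gapped ground state.

\begin{question}
Let $\omega$ be the unique ground state of a translation invariant finite range Hamiltonian on $\bbZ^2$, and suppose that it is gapped. Does $\omega$ have summable decay, and does it satisfy Haag duality?
\end{question}

\end{document}
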